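# Bilinear shifts of Weyl sums: Hua's sixth moment for cubes, Waring's problem and Weyl's inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $x_1^3+x_2^3+x_3^3=y_1^3+y_2^3+y_3^3$ has $O(N^{7/2-1/12+\varepsilon})$ solutions in positive integers up to $N$. This is an unconditional power saving over Hua's bound of 1938. We also obtain a power-saving asymptotic formula for sums of eight cubes, and the asymptotic formula in Waring's problem for 13 fourth powers and for $k^2-3k+O(\sqrt k)$ $k$th powers. Finally, we improve the exponent $1/(k(k-1))$ in Weyl's inequality for every $k\ge6$, by a factor tending to 2.

## 1. Results

Let $k\ge3$, and write
$$K=k(k+1),\qquad e(x)=e^{2\pi ix},\qquad f(\alpha)=f(\alpha;N)=\sum_{1\le n\le N}e(\alpha n^k).$$
Let $R_{s,k}(n)$ count the representations of $n$ as a sum of $s$ positive $k$th powers, and let $\mathfrak S_{s,k}(n)$ be the usual singular series. Let $\widetilde G(k)$ be the least $s_0$ such that, for all $s\ge s_0$,
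$$R_{s,k}(n)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\mathfrak S_{s,k}(n)n^{s/k-1}+o(n^{s/k-1}).\tag{1}$$

### Cubes

For $k=3$, Hua's lemma [Hua] gives $\int_0^1|f|^6\ll N^{7/2+\varepsilon}$. To our knowledge, all later unconditional improvements are logarithmic, the best being Vaughan's $N^{7/2}(\log N)^{\varepsilon-5/2}$ [V3]. Smaller exponents are known when the variables are restricted, for instance to smooth numbers. Hooley [Ho] and Heath-Brown [HB2] obtained $N^{3+\varepsilon}$ under unproved hypotheses on Hasse–Weil $L$-functions.

Vaughan [V1] proved (1) for eight cubes. There too the saving is logarithmic: Boklan [Bok] obtained the error term $O(n^{5/3}(\log n)^{\varepsilon-3})$.

**Theorem 1.** *For every $\varepsilon>0$,*
$$\int_0^1\Big|\sum_{n\le N}e(\alpha n^3)\Big|^6d\alpha\ll N^{41/12+\varepsilon},$$
*and*
$$R_{8,3}(n)=\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\mathfrak S_{8,3}(n)n^{5/3}+O(n^{5/3-1/18+\varepsilon}).$$

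### Higher powers

The best previous bounds for $\widetilde G(k)$ with $k\ge4$ combine Wooley's minor arc estimate [W1] with the sharp form of Vinogradov's mean value theorem [BDG, W2, W3]. For large $k$ they give $\widetilde G(k)\le k^2-k+O(\sqrt k)$; see Bourgain [B1] and Wooley [W3]. The recent bound $G(k)\ll k$ of Chow and Dietmann [CD] uses restricted variables and does not give (1).

**Theorem 2.** *We have $\widetilde G(k)\le k^2-3k+O(\sqrt k)$. For small $k$ we have the following upper bounds for $\widetilde G(k)$.*

| $k$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| previous | 15 | 23 | 34 | 47 | 61 | 78 | 97 |
| new | 13 | 21 | 30 | 42 | 56 | 72 | 89 |

### Weyl's inequality

**Theorem 3.** *Let $P$ be a real polynomial of degree $k$ with leading coefficient $\alpha$. Suppose that $|\alpha-b/r|\le r^{-2}$, where $r\ge1$ and $(b,r)=1$. Then*
$$\sum_{n\le N}e(P(n))\ll_{k,\varepsilon}N^{1+\varepsilon}\Big(\frac1r+\frac1N+\frac r{N^k}\Big)^{\sigma_k},\qquad \sigma_k=\frac{2k-1}{k(k+1)^2}.$$

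The previous exponent was the larger of Weyl's $2^{1-k}$ and $1/(k(k-1))$ [B1, Theorem 5]. Our $\sigma_k$ exceeds both for every $k\ge6$, and $\sigma_k\sim2/k^2$. Hu's recent inverse theorem [Hu] has the same threshold $1/(k(k-1))$. His paper also surveys refinements, such as [HB1], for special polynomials and restricted ranges of $r$.

### Large values

Theorems 1 and 2 follow from the next estimate. Wooley's minor arc estimate corresponds to $\eta=1$.

**Theorem 4.** *Let $d$ be an integer with $1\le d\le k-2$, and suppose that*
$$\max\Big(\frac2k,\frac1{d+1}\Big)\le\eta<1,\qquad 0<v<\min\Big(\frac1k,\frac\eta d\Big).$$
*Then, uniformly for $1\le V\le N^v$,*
$$\operatorname{meas}\{\alpha\in[0,1]:|f(\alpha)|\ge N/V\}\ll N^{-k+\varepsilon}\big(V^{2k}+V^KN^{\eta-2}\big).\tag{2}$$

### The method and its sources

Vinogradov's method turns one large Weyl sum into $N$ large sums by translating the polynomial. The translates lie on a curve in coefficient space, and the mean value theorem limits how many separated large values there can be.

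Our method loosely resembles the bilinear method of Oh [Oh], which builds on Bourgain [B2] and Bourgain–Demeter [BD]. Oh replaces the moment curve by a surface and obtains non-degeneracy from two transverse points of the curve. He then reaches the final scale in many small steps, following Pramanik and Seeger [PS]. Our own three steps are arithmetic.

1. The bilinear substitution $n=a+qh$, with $q\asymp Q$, replaces the curve of $N$ translates by a surface of about $NQ$ points. For $\alpha n^k$, these lie on the cone over a moment curve with parameter $a/q$.
2. If two transverse points, meaning that $aq'-a'q\ne0$, are close modulo 1, then $\alpha q^{k-2}$ has an unusually good rational approximation.
3. Building $q$ one small prime at a time excludes such approximations for most $q$.

Shifting by products and counting coincidences goes back to Burgess [Bu]. Lemma 5 is a variant of a standard argument; compare [HB3]. Our moduli, the removal of common factors, and the count of large values in a coset in Section 5 have close analogues in [CD].

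## 2. Notation and quoted results

Write $\mathbb T=\mathbb R/\mathbb Z$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. The real number $N$ is large. Implied constants may depend on the fixed parameters $k,s,d,\eta,v,m,\varepsilon$. We write $X\lesssim Y$ if $X\ll N^\varepsilon Y$ for every $\varepsilon>0$.

Besides Weyl's classical inequality, the divisor bound and the large sieve, we use the following three results.

**(A) Vinogradov's mean value theorem** [BDG, W2]. For $j\ge1$, $H\ge1$ and $|c_h|\le1$,
$$\int_{\mathbb T^j}\Big|\sum_{|h|\le H}c_he(x_1h+\dots+x_jh^j)\Big|^{j(j+1)}dx\ll H^{j(j+1)/2+\varepsilon}.$$
The coefficients $c_h$ are harmless because the exponent is even.

**(B) The inequalities of Hua and Bourgain** [B1, Theorems 9 and 10]. If $1\le w\le k$ is an integer and $u=2^w$ or $u=w(w+1)$, then
$$\int_0^1|f|^u\lesssim N^{u-w}.$$

**(C) Vaughan's approximation** [V2, Theorems 4.1, 4.2 and 7.3]. Let $\alpha=b/r+\beta$ with $(b,r)=1$. Put $X=r(1+N^k|\beta|)$ and
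$$f^*=\frac1r\sum_{x=1}^re(bx^k/r)\int_0^Ne(\beta t^k)\,dt.$$
Then $f(\alpha)=f^*+O(X^{1/2+\varepsilon})$ and $f^*\ll NX^{-1/k}$.

Define
$$\Psi(\alpha)=\min_{r\ge1}\big(r+N^k\|r\alpha\|\big).$$
The minimum is attained at a reduced fraction, so (C) applies with $X=\Psi(\alpha)$. Summing over $r\le Y$ gives
$$\operatorname{meas}\{\alpha\in\mathbb T:\Psi(\alpha)\le Y\}\le2Y^2N^{-k}.\tag{3}$$

## 3. Three lemmas

Fix $0<\eta<1$ and an integer $m\ge1$, and put
$$H=N^\eta,\qquad Q=N/H,\qquad Z=Q^{1/m}.$$
Let $\mathcal P_i$ be the set of primes in $(2^{i-1}Z,2^iZ]$, and let
$$\mathcal Q=\{p_1\cdots p_m:p_i\in\mathcal P_i\}.$$
Every $q\in\mathcal Q$ is squarefree and satisfies $Q<q\ll Q$. Also $|\mathcal Q|\gg Q(\log N)^{-m}$.

For $x\in\mathbb T^k$, let
$$T(x)=\frac1H\max_J\Big|\sum_{h\in J}e(x_1h+\dots+x_kh^k)\Big|,$$
where $J$ runs over the subintervals of $[-H,H]$. We say that $x$ and $y$ **collide** if $\|x_i-y_i\|\le H^{-i}$ for $1\le i\le k$.

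The nonconstant coefficients of $P(a+qh)$, as a polynomial in $h$, form the point
$$\Phi_P(a,q)=\big(q^iP^{(i)}(a)/i!\big)_{1\le i\le k}\in\mathbb T^k.$$
For $q\in\mathcal Q$ we have
$$\Big|\sum_{n\le N}e(P(n))\Big|\ll\sum_{1\le a\le N}T(\Phi_P(a,q)).\tag{4}$$
Indeed, the terms with $n\equiv a\pmod q$ have a sum of modulus at most $HT(\Phi_P(a,q))$, and each class has $\gg H$ representatives $a\in[1,N]$. For the same reason, (4) holds with both $n$ and $a$ restricted to be coprime to $q$.

**Lemma 5.** *Let $1\le j\le k$ and $x^{(1)},\dots,x^{(M)}\in\mathbb T^k$. Suppose that, for each $i>j$, the $i$th coordinates of these points lie in $O(1)$ arcs of length $H^{-i}$. Let $\mathcal N$ count the ordered pairs $(l,l')$, including those with $l=l'$, for which $x^{(l)}$ and $x^{(l')}$ collide. Then*
$$\Big(\frac1M\sum_lT(x^{(l)})\Big)^{j(j+1)}\lesssim\frac{\mathcal N}{M^2}.$$

*Proof.* Put $\kappa=j(j+1)$. Partition $\mathbb T^k$ into boxes $B$ with sides $1/\lceil H^i\rceil$, and let $T_B=\sup_BT$. If $x,y\in B$, then $\sum_i(x_i-y_i)h^i$ has variation $O(1)$ on $[-H,H]$. Partial summation therefore gives $T_B\ll T(y)$ for every $y\in B$.

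Let $S(y)=\sum_{|h|\le H}e(y_1h+\dots+y_kh^k)$. Detecting the interval $J$ by Fourier inversion gives
$$T(y)\ll\frac1H\int_0^1|S(y_1+t,y_2,\dots,y_k)|\min(H,\|t\|^{-1})\,dt.$$
By Minkowski's inequality and (A), uniformly in $y_{j+1},\dots,y_k$,
$$\int_{\mathbb T^j}T(y)^\kappa\,dy_1\cdots dy_j\lesssim H^{-\kappa/2}.$$

The first $j$ sides of a box have product $\asymp H^{-\kappa/2}$. Hence $\sum T_B^\kappa\lesssim1$, where the sum is over boxes whose last $k-j$ sides are prescribed. The given points require only $O(1)$ choices of these sides.

Let $n_B$ be the number of $l$ with $x^{(l)}\in B$. Hölder's inequality, applied over the occupied boxes, gives
$$\sum n_BT_B\le\Big(\sum n_B\Big)^{1-2/\kappa}\Big(\sum n_B^2\Big)^{1/\kappa}\Big(\sum T_B^\kappa\Big)^{1/\kappa}\lesssim M^{1-2/\kappa}\mathcal N^{1/\kappa}.\qquad\square$$

Given $R\ge1$, let $\mathcal M(\delta)$ be the set of real $\beta$ with $\|r\beta\|\le\delta$ for some integer $1\le r\le R$.

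**Lemma 6.** *Let $1\le\ell\le k$, $R\le N^3$ and $2R\delta(2^mZ)^\ell<1$. If $\alpha\notin\mathcal M(\delta Q^{-\ell})$, then $\alpha q^\ell\notin\mathcal M(\delta)$ for at least half of the $q\in\mathcal Q$.*

*Proof.* Suppose that $\delta'\le\delta$ and $\beta\notin\mathcal M(\delta'Z^{-\ell})$. Call $p\in\mathcal P_i$ bad if $|r\beta p^\ell-b|\le\delta'$ for some integers $b$ and $1\le r\le R$. We claim that there are $O(1)$ bad primes.

Two such triples $(p,r,b)$ and $(p',r',b')$ satisfy
$$|br'p'^\ell-b'rp^\ell|\le2R\delta(2^mZ)^\ell<1.$$
So all the fractions $b/(rp^\ell)$ equal one reduced fraction $b_0/r_0$, with $r_0\le N^{O(1)}$. If a bad prime $p$ did not divide $r_0$, we would have $r_0\mid r$. Then $r_0\le R$ and
$$|r_0\beta-b_0|\le\frac{r_0\delta'}{rp^\ell}\le\delta'Z^{-\ell},$$
contrary to the assumption on $\beta$. Thus every bad prime divides $r_0$. Since $Z$ is a fixed positive power of $N$, the claim follows.

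Now choose $p_1,\dots,p_m$ in turn, keeping
$$\alpha(p_1\cdots p_i)^\ell\notin\mathcal M(\delta Z^{-\ell(m-i)}).$$
Each step excludes $O(1)$ primes, so a proportion $1-o(1)$ of $\mathcal Q$ survives. $\square$

**Lemma 7.** *Let $a,q$ be coprime positive integers and let $0\le\ell\le t$. Suppose that $\|\beta q^ia^{t-i}\|\le\rho_i$ for $\ell\le i\le t$, and that $q\rho_i+a\rho_{i+1}<1$ for $\ell\le i<t$. Then $\|\beta q^\ell\|\le\rho_tq^{\ell-t}$.*

*Proof.* Let $b_i$ be an integer nearest to $\beta q^ia^{t-i}$. Then $|qb_i-ab_{i+1}|<1$, so $qb_i=ab_{i+1}$. Hence $q^{t-\ell}b_\ell=a^{t-\ell}b_t$, and therefore $q^{t-\ell}\mid b_t$. Divide the inequality $|\beta q^t-b_t|\le\rho_t$ by $q^{t-\ell}$. $\square$

## 4. Proof of Theorem 3

Fix $3/(k+1)<\eta<1$. Write $S=\sum_{n\le N}e(P(n))$ and $\Psi=\Psi(\alpha)$. We shall prove that
$$\Big(\frac{|S|}N\Big)^K\lesssim\Big(\frac1Q+\frac1\Psi\Big)\Big(\frac1N+\frac1\Psi\Big).\tag{5}$$

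Put $R=CNQ$ and $\delta=CQH^{1-k}$. Then $R\delta=C^2N^3H^{-k-1}$ decays like a fixed power of $N$. Choose $m$ so large that Lemma 6 applies with $\ell=k-1$ for large $N$. Then take the constant $C$ large in terms of $k$ and $m$.

If $P(x)=\alpha x^k+\gamma x^{k-1}+\cdots$, the last two coordinates of $\Phi_P(a,q)$ are
$$q^{k-1}(k\alpha a+\gamma)\quad\text{and}\quad\alpha q^k.$$
In each of two cases we choose $\mathcal Q'\subset\mathcal Q$ with $|\mathcal Q'|\ge|\mathcal Q|/2$. Let $\mathcal N$ count the colliding pairs among the points $\Phi_P(a,q)$ with $1\le a\le N$ and $q\in\mathcal Q'$. By (4) and Lemma 5 with $j=k$,
$$(|S|/N)^K\lesssim\mathcal N/(NQ)^2.\tag{6}$$

**Case 1: $\alpha\notin\mathcal M(\delta Q^{1-k})$.** By Lemma 6 we may take $\mathcal Q'$ to be the set of $q$ with $\alpha q^{k-1}\notin\mathcal M(\delta)$.

Fix $q,q'\in\mathcal Q'$. Suppose that $\Phi_P(a,q)$ collides with $\Phi_P(a',q')$, and that $\Phi_P(a+t,q)$ collides with $\Phi_P(a'+t',q')$. Then
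$$\|\alpha(q^k-q'^k)\|\le H^{-k},\qquad\|k\alpha(q^{k-1}t-q'^{k-1}t')\|\le2H^{1-k}.$$
With $D=q't-qt'$ we have the identity
$$q'(q^{k-1}t-q'^{k-1}t')-t'(q^k-q'^k)=q^{k-1}D.$$
It follows that
$$\|kD\alpha q^{k-1}\|\le2q'H^{1-k}+kNH^{-k}\le\delta.$$
Since $|kD|\le R$, the choice of $\mathcal Q'$ forces $D=0$. Thus $t$ is a multiple of $q/\gcd(q,q')$, and $t$ determines $t'$. This leaves $O(H\gcd(q,q'))$ collisions for the pair $q,q'$. Hence
$$\mathcal N\ll H\sum_{q,q'\ll Q}\gcd(q,q')\lesssim HQ^2=NQ,$$
and (5) follows from (6).

**Case 2: $\alpha\in\mathcal M(\delta Q^{1-k})$.** Write $\alpha=b_0/r_0+\beta$, with $(b_0,r_0)=1$, $r_0\le R$ and $r_0|\beta|\le\delta Q^{1-k}$. Put $W=1+N^k|\beta|$, so that $r_0W\ge\Psi$. Let $\mathcal Q'$ consist of the $q$ coprime to $r_0$. This excludes only $O(1)$ primes from each $\mathcal P_i$.

Suppose that an integer $y\ll NQ^{k-1}$ satisfies $\|\alpha y\|\le2H^{1-k}$. Both $r_0\|\alpha y\|$ and $r_0|\beta y|$ are then $O(R\delta)=o(1)$, so $\|b_0y/r_0\|<1/r_0$. Therefore
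$$r_0\mid y\quad\text{and}\quad|\beta y|=\|\alpha y\|.\tag{7}$$

Fix $(a,q)$, and consider the pairs $(a',q')$ giving a collision with it. Taking $y=q^k-q'^k$ in (7), and using $\|\alpha y\|\le H^{-k}$, we find that
$$q'^k\equiv q^k\pmod{r_0},\qquad|q-q'|\ll Q/W.$$
Since $(q,r_0)=1$, the congruence has $O(r_0^\varepsilon)$ solutions modulo $r_0$. So there are $\lesssim1+Q/\Psi$ choices of $q'$.

For a given $q'$, let $t$ be the difference of two possible values of $a'$. Taking $y=kq'^{k-1}t$ in (7) gives $r_0\mid kt$ and $|t|\ll N/W$. So there are $O(1+N/\Psi)$ choices of $a'$. Thus
$$\mathcal N\lesssim NQ(1+Q/\Psi)(1+N/\Psi),$$
and (5) again follows from (6).

**Conclusion.** With $Y=\min(N,\Psi)$, the right side of (5) is $O(Y^{\eta-2})$. If $1\le r'<r/2$, then $\|r'\alpha\|\ge1/r-r'/r^2\ge1/(2r)$. Hence $\Psi\ge\frac12\min(r,N^k/r)$, and
$$|S|\lesssim N\Big(\frac1r+\frac1N+\frac r{N^k}\Big)^{(2-\eta)/K}.$$
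As $\eta$ decreases to $3/(k+1)$, the exponent tends to $\sigma_k$. Taking $\eta$ close enough in terms of $\varepsilon$ proves the theorem. $\square$

## 5. Proof of Theorem 4

Increasing $\eta$ slightly costs only a factor $N^\varepsilon$, so we may assume that $\eta>\max(2/k,1/(d+1))$. There is then a constant $c>0$ such that
$$\max\big(Q^2H^{2-k},\ QH^{-d},\ V^2/H,\ V^d/H\big)\le N^{-c}.\tag{8}$$
Choose $m$ so that $Z^k\le N^{c/2}$. With $C$ large in terms of $k$ and $m$, put
$$R=CNQ,\qquad\delta=CH^{1-k},\qquad L=k!.$$
Since $R\delta=C^2Q^2H^{2-k}$, Lemma 6 applies with $\ell=k-2$.

### Step 1. Reductions

Let $E^*(N,V)$ be the set of $\alpha\in\mathbb T$ such that
$$|f(\alpha;N)|\ge N/V,\qquad|f(g^k\alpha;N/g)|<g^{-1/4}N/V\quad\text{for all integers }g\ge2.$$
It suffices to prove the bound (2) for $E^*(N,V)$.

To see this, suppose that $|f(\alpha;N)|\ge N/V$. Take the largest $g\ge1$ for which $|f(g^k\alpha;N/g)|\ge g^{-1/4}N/V$. The trivial bound gives $g\le V^{4/3}\le N^{4/9}$. By maximality,
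$$g^k\alpha\in E^*(N/g,Vg^{-3/4}),$$
and $1\le Vg^{-3/4}\le(N/g)^v$. Multiplication by $g^k$ preserves measure on $\mathbb T$. The bounds for these sets therefore sum to
$$\lesssim N^{-k}\sum_g\big(V^{2k}g^{-k/2}+V^KN^{\eta-2}g^{k+2-3K/4}\big).$$
Both series converge for $k\ge3$, which proves the reduction.

Next suppose that $\alpha\in E^*(N,V)$ and $\Psi(\alpha)\le2R$. By (C),
$$N/V\ll N\Psi(\alpha)^{-1/k}+N^{1+\varepsilon}H^{-1/2}.$$
The last term is $o(N/V)$ by (8), so $\Psi(\alpha)\ll V^k$. By (3), these $\alpha$ have measure $O(V^{2k}N^{-k})$.

It remains to treat $E=\{\alpha\in E^*(N,V):\Psi(\alpha)>2R\}$. We shall prove that every nonempty $N^{-k}$-separated set $A\subset E$ with $|A|\le N^k/Q$ satisfies
$$|A|\lesssim\frac{V^K}{NQ}.\tag{9}$$
Since $vK<k+1$, this bound rules out $|A|=\lfloor N^k/Q\rfloor$. The size restriction is therefore automatic, and (9) holds for a maximal separated subset $A$ of $E$. Then
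$$\operatorname{meas}E\le2N^{-k}|A|\lesssim N^{-k}V^KN^{\eta-2},$$
as required.

Fix a set $A$ as in (9). Write
$$\Phi(\alpha,a,q)=\Big(\binom ki\alpha q^ia^{k-i}\Big)_{1\le i\le k},\qquad U_q=\{1\le a\le N:(a,q)=1\}.$$
Then $|U_q|\asymp N$ for $q\in\mathcal Q$. For $\alpha\in A$, Möbius inversion gives
$$\Big|\sum_{n\in U_q}e(\alpha n^k)\Big|=\Big|\sum_{g\mid q}\mu(g)f(g^k\alpha;N/g)\Big|\ge(1-2^mZ^{-1/4})\frac NV.$$
The coprime form of (4) now yields
$$\sum_{a\in U_q}T(\Phi(\alpha,a,q))\gg N/V\qquad(\alpha\in A,\ q\in\mathcal Q).\tag{10}$$

If $\Phi(\alpha,a,q)$ and $\Phi(\alpha',a',q')$ collide, then the numbers
$$z_i=L(\alpha q^ia^{k-i}-\alpha'q'^ia'^{k-i})$$
satisfy
$$\|z_i\|\le LH^{-i}\qquad(1\le i\le k).\tag{11}$$

### Step 2. Transverse points do not collide

Call $(\alpha,q)\in A\times\mathcal Q$ **good** if $\alpha q^{k-2}\notin\mathcal M(\delta)$. We have $\delta Q^{2-k}=RN^{-k}$, so $\Psi(\alpha)>2R$ implies $\alpha\notin\mathcal M(\delta Q^{2-k})$. By Lemma 6, at least half of all pairs are good.

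*Claim. Let $(\alpha,q)$ be good, let $q'\in\mathcal Q$, and let $a\in U_q$ and $a'\in U_{q'}$. If $\Phi(\alpha,a,q)$ collides with $\Phi(\alpha',a',q')$ for some $\alpha'$, then $(a,q)=(a',q')$.*

Put $D=aq'-a'q$. The terms containing $\alpha'$ cancel in the identity
$$q'z_i-a'z_{i+1}=LD\alpha\,q^ia^{k-1-i}\qquad(1\le i\le k-1).$$
By (11), it follows that
$$\|LD\alpha\,q^ia^{k-1-i}\|\ll QH^{-i}.$$
Apply Lemma 7 with $\beta=LD\alpha$, $t=k-1$ and $\ell=k-2$. Its hypothesis holds because $Q^2H^{2-k}=o(1)$. We obtain
$$\|LD\alpha q^{k-2}\|\ll H^{1-k},\qquad|LD|\ll NQ,$$
with constants depending only on $k$ and $m$. Since $C$ is large and $(\alpha,q)$ is good, this forces $D=0$. Both $a/q$ and $a'/q'$ are reduced, so the claim follows.

### Step 3. Collisions with the same $a$ and $q$

Given $q\in\mathcal Q$ and $j\ge1$, call $\alpha,\alpha'$ **$j$-neighbours** if
$$\alpha-\alpha'\in\frac1{Lq^j}\mathbb Z+[-N^{-k},N^{-k}].$$
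Every point is its own neighbour, and $j$-neighbours are also $(j+1)$-neighbours. We need three facts.

**(i)** *If $\Phi(\alpha,a,q)$ and $\Phi(\alpha',a,q)$ collide for some $a\in U_q$, then $\alpha,\alpha'$ are $d$-neighbours.*

Apply Lemma 7 to (11), with $\beta=L(\alpha-\alpha')$, $t=k$ and $\ell=d$. This is permitted because $QH^{-d}=o(1)$. It gives
$$\|Lq^d(\alpha-\alpha')\|\le LH^{-k}q^{d-k}\le Lq^dN^{-k}.$$

**(ii)** *Let $1\le j<d$. If $\alpha,\alpha'$ are $(j+1)$-neighbours but not $j$-neighbours, then $\Phi(\alpha,a,q)$ and $\Phi(\alpha',a,q)$ collide for $O(NH^{-j})$ values of $a\in U_q$.*

Write $L(\alpha-\alpha')=b/q^{j+1}+O(N^{-k})$ with $q\nmid b$. Let $b/q=b_1/q_1$ in lowest terms, so that $q_1>1$. At a collision, (11) with $i=j$ gives
$$\|b_1a^{k-j}/q_1\|\ll H^{-j}.$$
The residue of $b_1a^{k-j}$ modulo $q_1$ is nonzero, so it has $O(q_1H^{-j})$ possible values. Each value arises from at most $k^m$ classes of $a$ modulo $q_1$, because $q_1$ is a product of at most $m$ distinct primes. Each class contains $O(N/q_1)$ elements of $U_q$. This proves (ii).

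**(iii)** *Let $\nu$ be the mean, over $(\alpha,q)\in A\times\mathcal Q$, of the number of 1-neighbours of $\alpha$ in $A$. Then $\nu\lesssim1$.*

Put $Y=\lfloor N^k/2\rfloor$ and
$$F(x)=4\Big|Y^{-1}\sum_{0\le n<Y}e(nx)\Big|^2,\qquad G(n)=\sum_{\alpha\in A}e(n\alpha).$$
Then $F(x)\ge1$ for $\|x\|\le N^{-k}$. The Fourier coefficients of $F$ are $O(N^{-k})$ and vanish for $|n|>N^k$. Hence
$$\nu|A||\mathcal Q|\le\sum_{q\in\mathcal Q}\ \sum_{b\bmod Lq}\ \sum_{\alpha,\alpha'\in A}F\Big(\alpha-\alpha'-\frac b{Lq}\Big)\ll\frac Q{N^k}\sum_{q\in\mathcal Q}\sum_{\substack{|n|\le N^k\\ q\mid n}}|G(n)|^2.$$
The terms with $n=0$ contribute $O(Q^2|A|^2N^{-k})=O(Q|A|)$. Every other $n$ has $\lesssim1$ divisors, and the large sieve gives
$$\sum_{|n|\le N^k}|G(n)|^2\ll N^k|A|.$$
Thus $\nu|A||\mathcal Q|\lesssim Q|A|$, which proves (iii).

Let $A_q$ be the set of $\alpha\in A$ such that $(\alpha,q)$ is good and $\alpha$ has at most $4\nu$ 1-neighbours in $A$. By Step 2 and Markov's inequality,
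$$\sum_{q\in\mathcal Q}|A_q|\ge\tfrac14|A||\mathcal Q|.\tag{12}$$

### Step 4. Counting collisions for one modulus

Fix $q$ with $A_q\ne\emptyset$. For $\mathcal C\subset A_q$, let $\mathcal N_q(\mathcal C)$ count the triples $(\alpha,\alpha',a)\in\mathcal C^2\times U_q$ for which $\Phi(\alpha,a,q)$ and $\Phi(\alpha',a,q)$ collide. We show that, uniformly in $q$,
$$\mathcal N_q(A_q)\lesssim N|A_q|.\tag{13}$$
For $d=1$, which is all that Theorem 1 needs, this is immediate from (i), (iii) and the definition of $A_q$.

In general, let $\nu_j$ be the largest number of $j$-neighbours in $A_q$ of a point of $A_q$. We prove by induction that
$$\nu_j\lesssim H^{j-1}\qquad(1\le j\le d).\tag{14}$$
The case $j=1$ holds by construction. If (14) holds for all indices up to $j$, then by (ii) the pairs of $j$-neighbours contribute
$$\ll N|\mathcal C|\sum_{i=1}^j\nu_iH^{1-i}\lesssim N|\mathcal C|\tag{15}$$
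to $\mathcal N_q(\mathcal C)$, for any $\mathcal C\subset A_q$.

Suppose now that $j<d$. Take a point of $A_q$ whose number of $(j+1)$-neighbours in $A_q$ is $\nu_{j+1}$. Split these neighbours according to the sign of the error in $[-N^{-k},N^{-k}]$. This gives a set $\mathcal C\subset A_q$ of pairwise $(j+1)$-neighbours with $|\mathcal C|\ge\nu_{j+1}/2$. By (15) and (ii),
$$\mathcal N_q(\mathcal C)\lesssim N|\mathcal C|+N|\mathcal C|^2H^{-j}.$$

For fixed $a\in U_q$ and $i>j$, the $i$th coordinates of the points $\Phi(\alpha,a,q)$ with $\alpha\in\mathcal C$ differ by elements of $L^{-1}\mathbb Z+O(H^{-i})$. So Lemma 5 applies to these points with this value of $j$. Take roots, average over $a$ using Hölder's inequality, and apply (10). The result is
$$V^{-j(j+1)}\lesssim\frac{\mathcal N_q(\mathcal C)}{N|\mathcal C|^2}\lesssim\frac1{|\mathcal C|}+H^{-j}.$$
By (8), $V^{j(j+1)}\le V^{jd}\le H^jN^{-c}$. The term $H^{-j}$ can therefore be absorbed into the left side, and $|\mathcal C|\lesssim V^{j(j+1)}\le H^j$.

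This proves (14). Fact (i), together with (15) for $j=d$, now gives (13).

### Step 5. Conclusion

Apply Lemma 5 with $j=k$ to the family
$$\Phi(\alpha,a,q)\qquad(q\in\mathcal Q,\ \alpha\in A_q,\ a\in U_q).$$
By (12), it has $M\gtrsim NQ|A|$ members. By (10), the mean of $T$ over the family is $\gg1/V$. By Step 2 and (13), the number of colliding pairs is
$$\mathcal N=\sum_q\mathcal N_q(A_q)\lesssim NQ|A|.$$
Hence $V^{-K}\lesssim1/(NQ|A|)$. This is (9), and Theorem 4 follows. $\square$

## 6. Proofs of Theorems 1 and 2

### The sixth moment

Take $k=3$, $d=1$, $\eta=2/3$ and $v=7/24$ in Theorem 4. For $1\le V\le N^{7/24}$, the set where $N/V\le|f|\le2N/V$ contributes
$$\lesssim N^3(1+V^6N^{-4/3})\ll N^{41/12}$$
to $\int_0^1|f|^6$. We can cover $\{|f|\ge N^{17/24}\}$ by $O(\log N)$ such sets. By (B), the complement contributes at most
$$N^{17/12}\int_0^1|f|^4\lesssim N^{41/12}.$$
This proves the first part of Theorem 1.

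### The circle method

Let $s>2k$ be an integer and let $N=n^{1/k}$, so that
$$R_{s,k}(n)=\int_0^1f(\alpha)^se(-n\alpha)\,d\alpha.$$
Put $\mathfrak M=\{\alpha\in\mathbb T:\Psi(\alpha)\le N\}$ and $\mathfrak m=\mathbb T\setminus\mathfrak M$.

In the notation of (C), $\mathfrak M$ is the disjoint union of the arcs $X\le N$ about the reduced fractions. On these arcs,
$$|f^s-f^{*s}|\lesssim N^{s-1/2}X^{-(s-1)/k}\le N^{s-1/2}X^{-2}.$$
For any $Y$, the arcs $X\le Y$ have total length $O(Y^2N^{-k})$. Summing dyadically, we see that replacing $f$ by $f^*$ costs $\lesssim N^{s-k-1/2}$. Extending the result to all $r$ and all real $\beta$ then costs $O(N^{s-k}N^{2-s/k})$. By the classical evaluation of the singular integral, $\mathfrak M$ therefore contributes the main term of (1), with error
$$\lesssim N^{s-k}\big(N^{-1/2}+N^{2-s/k}\big).\tag{16}$$

For $\alpha\in\mathfrak m$, Dirichlet's theorem gives a reduced fraction $b/r$ with $r\le2N^{k-1}$ and $|r\alpha-b|\le\frac12N^{1-k}$. Since $\Psi(\alpha)>N$, we have $r>N/2$. Weyl's inequality then gives $|f(\alpha)|\lesssim N^{1-2^{1-k}}$.

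Let $(u,w)$ be as in (B), with $u<s<K$, and let $d,\eta,v$ be as in Theorem 4. Use (2) dyadically where $|f|\ge N^{1-v}$, and use (B) elsewhere. This gives
$$\int_{\mathfrak m}|f|^s\lesssim N^{s-k}\Big(N^{-(s-2k)2^{1-k}}+N^{v(K-s)-2+\eta}+N^{k-w-v(s-u)}\Big).\tag{17}$$

### Eight cubes

Take $k=3$, $s=8$, $(u,w)=(4,2)$, $d=1$, $\eta=2/3$ and $v=7/24$. Then (17) is $\lesssim N^{5-1/6}$, and (16) is smaller. Since $N=n^{1/3}$, this completes the proof of Theorem 1. $\square$

### Higher powers

We can choose $v$ so that (17) saves a power of $N$ whenever
$$\frac{k-w}{s-u}<\min\Big(\frac1k,\ \frac\eta d,\ \frac{2-\eta}{K-s}\Big).\tag{18}$$
The saving persists for all larger $s$, because $|f|\le N$. Thus (18) implies $\widetilde G(k)\le s$. The following choices prove the table in Theorem 2.

| $k$ | $s$ | $(u,w)$ | $d$ | $\eta$ | left side of (18) | right side of (18) |
|---|---|---|---|---|---|---|
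| 4 | 13 | (8, 3) | 1 | 1/2 | 1/5 | 3/14 |
| 5 | 21 | (8, 3) | 1 | 1/2 | 2/13 | 1/6 |
| 6 | 30 | (8, 3) | 2 | 1/3 | 3/22 | 5/36 |
| 7 | 42 | (16, 4) | 2 | 1/3 | 3/26 | 5/42 |
| 8 | 56 | (16, 4) | 2 | 1/3 | 1/10 | 5/48 |
| 9 | 72 | (16, 4) | 2 | 1/3 | 5/56 | 5/54 |
| 10 | 89 | (16, 4) | 3 | 1/4 | 6/73 | 1/12 |

For large $k$, take
$$j=\lceil2\sqrt k\rceil,\qquad w=k-j,\qquad u=w(w+1),\qquad d=\lfloor\sqrt k\rfloor,\qquad\eta=\frac1{d+1},$$
and $s=k^2-3k+\lfloor11\sqrt k\rfloor$. Since $K-u=j(2k+1-j)$, the reciprocal of the left side of (18) is
$$2k+1-j-\frac{K-s}j=2k-4\sqrt k+O(1).$$
The reciprocals of the three terms on the right side are
$$k,\qquad k+O(\sqrt k),\qquad2k-\tfrac92\sqrt k+O(1).$$
So (18) holds for all large $k$, and Theorem 2 follows. $\square$

## References

[Bok] K. D. Boklan, *A reduction technique in Waring's problem, I*, Acta Arith. 65 (1993).

[B1] J. Bourgain, *On the Vinogradov mean value*, Proc. Steklov Inst. Math. 296 (2017); arXiv:1601.08173.

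[B2] J. Bourgain, *Decoupling, exponential sums and the Riemann zeta function*, J. Amer. Math. Soc. 30 (2017).

[BD] J. Bourgain and C. Demeter, *Decouplings for curves and hypersurfaces with nonzero Gaussian curvature*, J. Anal. Math. 133 (2017).

[BDG] J. Bourgain, C. Demeter and L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).

[Bu] D. A. Burgess, *On character sums and primitive roots*, Proc. London Math. Soc. (3) 12 (1962).

[CD] S. Chow and R. Dietmann, *A linear bound in Waring's problem*, arXiv:2611.29821.

[HB1] D. R. Heath-Brown, *Weyl's inequality, Hua's inequality, and Waring's problem*, J. London Math. Soc. (2) 38 (1988).

[HB2] D. R. Heath-Brown, *The circle method and diagonal cubic forms*, Phil. Trans. R. Soc. A 356 (1998).

[HB3] D. R. Heath-Brown, *A new kth derivative estimate for exponential sums via Vinogradov's mean value*, Proc. Steklov Inst. Math. 296 (2017).

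[Ho] C. Hooley, *On Hypothesis $K^*$ in Waring's problem*, in Sieve Methods, Exponential Sums, and their Applications in Number Theory, Cambridge University Press, 1997.

[Hu] X. Hu, *Improved Weyl bounds on short intervals*, arXiv:2609.02478.

[Hua] L.-K. Hua, *On Waring's problem*, Quart. J. Math. Oxford 9 (1938).

[Oh] C. Oh, *Small cap decoupling inequalities: Bilinear methods*, arXiv preprint, 2019.

[PS] M. Pramanik and A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[V1] R. C. Vaughan, *On Waring's problem for cubes*, J. Reine Angew. Math. 365 (1986).

[V2] R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge University Press, 1997.

[V3] R. C. Vaughan, *On some questions of partitio numerorum: tres cubi*, Glasgow Math. J. 63 (2021).

[W1] T. D. Wooley, *The asymptotic formula in Waring's problem*, Int. Math. Res. Not. 2012, no. 7.

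[W2] T. D. Wooley, *The cubic case of the main conjecture in Vinogradov's mean value theorem*, Adv. Math. 294 (2016).

[W3] T. D. Wooley, *Nested efficient congruencing and relatives of Vinogradov's mean value theorem*, Proc. London Math. Soc. 118 (2019).
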